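# Almost every real quadratic map is regular or stochastic: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Lyubich's theorem that almost every real quadratic map is regular or stochastic. We show directly that the infinitely renormalizable parameters have zero measure, using complex bounds, density of hyperbolicity, and one contraction estimate for quadratic differentials. Hyperbolicity of renormalization is not needed, and bounded and unbounded combinatorics are treated alike.

## 1. Introduction

The aim of this paper is to prove the Regular or Stochastic Theorem of [L4] without constructing a hyperbolic renormalization operator.

Let $P_c(z)=z^2+c$, $c\in[-2,1/4]$. The map is *regular* if it has an attracting cycle. It is *stochastic* if it has an absolutely continuous invariant probability measure on the real line.

**Theorem 1.1 (Regular or stochastic).** *For almost every $c\in[-2,1/4]$, the map $P_c$ is regular or stochastic.*

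Both types have positive measure: stochastic maps by Jakobson's theorem [J], and regular maps because they form an open and dense set [GS, L1].

Write $[-2,1/4]=\mathcal R\cup\mathcal N\cup\mathcal I$. Here $\mathcal R$ consists of the regular parameters, $\mathcal I$ of the infinitely renormalizable ones, and $\mathcal N$ of the rest. Theorem 1.1 is the combination of two statements.

**Theorem 1.2 (Lyubich [L2, Theorem B], Martens and Nowicki [MN]).** *Almost every parameter in $\mathcal N$ is stochastic.*

**Theorem 1.3.** *The set $\mathcal I$ has zero Lebesgue measure.*

Theorem 1.2 predates [L4]. It is quoted there, and we quote it too. The work of [L4] lies in Theorem 1.3, and that is what we prove anew.

For $c\in\mathcal I$, let $1=p_0<p_1<\dots$ be the renormalization periods. Call level $n$ *primitive* if $p_n\ne2p_{n-1}$. We derive Theorem 1.3 from the following result.

**Theorem 1.4 (Gaps).** *Suppose $c\in\mathcal I$ has infinitely many primitive levels. Then there are a constant $C$ and intervals $L_k\subset\mathcal R$ such that $0<|L_k|\to0$ and $\operatorname{dist}(c,L_k)\le C|L_k|$.*

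In [L4] such gaps come from uniform hyperbolicity of the full renormalization horseshoe. Its proof combines three theories:

- the bounded type theory of Sullivan, McMullen and Lyubich [S, McM2, L3];
- Hinkle's rigidity of parabolic towers [Hi];
- growth of puzzle and parapuzzle moduli [L1, L2].

Avila and Lyubich [AL] later simplified the stable half of that theorem, the contraction along hybrid classes. We know of no earlier proof of Theorem 1.3 that avoids hyperbolicity; see [D] for a recent survey. We neither use nor reprove the horseshoe theorem. Apart from classical quasiconformal theory, our proof of Theorem 1.3 needs only Theorems 2.2 and 2.3 below. Both concern real polynomials only, and both are also used in [L4].

Here is the idea. Deform the conformal structure on a neighborhood $V$ of a little Julia set, and spread it over the plane by the dynamics. This produces a nearby quadratic polynomial, provided the structure is Teichmüller equivalent on $V$ to its pull-back by the first return map $T$.

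The linearization of this condition is dual to $\mathrm{id}-T_*$, acting on quadratic differentials. A differential that leaves $V$ comes back as a bounded holomorphic one, and the central fold then cancels a definite part of it. This estimate does not depend on the level. It gives a disk of solutions of definite size, and it shows that the disk is transversal to the hybrid class. In the limit we obtain a non-trivial real family, which contains an interval of regular maps. The Koebe theorem carries that interval back to the $c$-line.

Several ideas are borrowed.

- Deducing measure zero from gaps is Lyubich's argument [L4].
- Contraction of the push-forward is Thurston's principle [DH2]. Its use for transversality, through $\mathrm{id}-f_*$, goes back to Epstein [E] and Tsujii [T].
- Our equation is an infinite-dimensional version of the one defining Epstein's deformation spaces (see [HK]).
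- The domain $V$ is built by Rivera-Letelier's method for nice sets [R, PR].
- Horizontal vectors and the infinitesimal pull-back argument come from [L3, ALM].

The new ingredients are the uniform estimate of Proposition 3.4 and its use in §§3.3–3.4.

**Notations.** $\mathbb D(x,r)$ is an open disk and $\mathbb D_r=\mathbb D(0,r)$. "Quasiconformal" is shortened to "qc". A domain, map or Beltrami coefficient is *real* if it is symmetric under complex conjugation. We write $\|q\|_X=\int_X|q|$, with respect to area.

## 2. Quadratic-like maps and their limits

### 2.1. Straightening

A *quadratic-like map* is a proper holomorphic map $g:\Omega'\to\Omega$ of degree two between topological disks $\Omega'\Subset\Omega$. Ours will all be even. The filled Julia set is denoted by $K(g)$. A *hybrid conjugacy* is a qc conjugacy near $K(g)$ whose $\bar\partial$-derivative vanishes a.e. on $K(g)$. We use three standard facts about maps with connected Julia set [DH1, McM1, McM2].

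**(S1)** Such a map is hybrid conjugate to a unique $P_{\chi(g)}$. The function $\chi$ is continuous, and it is real on real maps.

**(S2)** Let two such maps be hybrid conjugate. Then any qc homeomorphism between their closed fundamental annuli that respects the boundary dynamics extends to a hybrid conjugacy with the same dilatation.

**(S3)** The maps with $\operatorname{diam}K(g)=1$ and $\operatorname{mod}(\Omega\setminus\overline{\Omega'})\ge\nu>0$ form a compact set in the Carathéodory topology.

A holomorphic function $\dot g$ near $K(g)$ is *horizontal* if, near $K(g)$,
$$\dot g=w\circ g-g'w,\tag{2.1}$$
where $w$ is continuous and $\bar\partial w$ is bounded and vanishes a.e. on $K(g)$.

**Lemma 2.1.** *Let $K(g)$ be connected. Suppose the maps $\tilde g_t=g+t\dot g+O(t^2)$, defined on a fixed neighborhood of $K(g)$, are hybrid conjugate to $g$ for all small $t\ge0$. Then $\dot g$ is horizontal.*

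*Proof.* Take a smooth disk $D\supset K(g)$ in this neighborhood with $D'=g^{-1}(D)\Subset D$. There is a diffeomorphism $h_t:\mathbb C\setminus D'\to\mathbb C\setminus\tilde g_t^{-1}(D)$ that is the identity off $D$, is $O(t)$-close to the identity in $C^1$, and satisfies $\tilde g_t\circ h_t=g$ on $\partial D'$.

By (S2) it extends to a conjugacy whose Beltrami coefficient is $O(t)$ and vanishes a.e. on $K(g)$. The functions $(h_t-\mathrm{id})/t$ are then bounded and equicontinuous. Any limit $w$ of them as $t\to0$ has the required properties. ∎

### 2.2. A priori bounds and rigidity

For $c\in\mathcal I$, let $I^n\ni0$ be the symmetric interval of period $p_n$ with an endpoint fixed by $P_c^{p_n}$.

**Theorem 2.2 (Complex bounds [LS, Theorem A], [LY]).** *For $c\in\mathcal I$ there is $\nu>0$ with the following property. Each iterate $P_c^{p_n}$ has a real quadratic-like restriction $\Omega_n'\to\Omega_n$ of modulus at least $\nu$, whose filled Julia set is connected and meets $\mathbb R$ in $I^n$.*

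**Theorem 2.3 (Density of hyperbolicity [GS, L1]).** *The set $\mathcal R$ is dense in $[-2,1/4]$, and two parameters in $\mathcal I$ with the same combinatorics coincide.*

### 2.3. Separation

Fix a primitive level, drop its index, and put $f=P_c$. For $0<j<p$, let $I_j$ be the component of $f^{-(p-j)}(I)\cap\mathbb R$ containing $f^j(I)$. These intervals can touch $I$ only at a period doubling [MS], so here they are disjoint from $I$.

**Lemma 2.4.** *Let $g=f^p:\Omega'\to\Omega$ be as in Theorem 2.2, and let $\Omega''=g^{-1}(\Omega')$. Then $f^j(\Omega'')\cap\Omega'=\emptyset$ for $0<j<p$.*

*Proof.* The conformal map $f^{p-j}:f^j(\Omega')\to\Omega$ conjugates $f^p:f^j(\Omega'')\to f^j(\Omega')$ to $g|\Omega''$. So the former is a real quadratic-like map, up to translation, with critical point $x\in I_j$.

Suppose $f^j(\Omega'')$ meets $\Omega'$. By symmetry there is a common point $z$ with $f^p(z)$ in the upper half-plane $\mathbb H$. Let $\phi$ be the branch of $f^{-p}$ on $\mathbb H$ that sends $f^p(z)$ to $z$. It extends continuously to $\mathbb R$. Since $\Omega\cap\mathbb H$ is connected, $\phi$ maps it into $\Omega'$, and hence $\phi(f^p(0))=0$. In the same way $\phi(f^p(x))=x$.

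Now $\phi$ is a composition of branches of $\sqrt{z-c}$. So the real points where it takes real values form an interval, on which it is monotone. Thus $f^p$ is monotone between $0$ and $x$.

The map $f^p$ sends each of $I$ and $I_j$ into itself, and endpoints to endpoints. It therefore maps the closed gap between them homeomorphically onto itself, and has a non-repelling fixed point there. This is impossible for $c\in\mathcal I$. ∎

### 2.4. The limit map

From here through §4.1, $c$ is a fixed parameter as in Theorem 1.4, and $n$ runs over its primitive levels. We pass to subsequences freely. **All assertions are made for large $n$, and constants do not depend on $n$.**

Conjugate $P_c$ by a real linear map to a polynomial $f_n$, normalized as follows. The quadratic-like map $g_n=f_n^{p_n}$ has a filled Julia set $K_n$ of diameter one, and $g_n|\mathbb R$ has a local minimum at $0$. By (S3) we may assume that $g_n$ converges to a real quadratic-like map $g$ with connected filled Julia set $K$. Put $v_n=g_n(0)$ and $v=g(0)$.

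All cycles of $g_n$ are repelling. Hence $g$ has no attracting cycle, and in particular $0$ is not periodic for $g$. Also $\chi(g)\le-3/4$, so $K\cap\mathbb R=[-\beta,\beta]$, where $\beta$ is a repelling fixed point.

Choose a smooth real disk $D_0\supset K$, compactly contained in the domain of $g$, with $g^{-1}(D_0)\Subset D_0$. Put $D_k=g^{-k}(D_0)$. These disks do not depend on $n$, and they shrink to $K$. Preimages under $g_n$ always refer to the quadratic-like map. Lemma 2.4 gives
$$f_n^j\big(g_n^{-1}(D_0)\big)\cap D_0=\emptyset,\qquad 0<j<p_n.\tag{2.2}$$

Repelling periodic points are dense in $\partial K$ and persist under perturbation, and $\partial D_k$ approaches $\partial K$. Therefore:

**(2.3)** *For every $\eta>0$ and every large $k$, the curve $\partial D_k$ lies within distance $\eta$ of $K_n$ once $n$ is large enough.*

## 3. Parameter disks of definite size

In this section we write $f=f_n$ and $p=p_n$. The objects $V,U,A,T,G,S,u$ constructed below also depend on $n$.

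### 3.1. A nice domain

By (2.2), if a component of $f^{-l}(D_0)$ meets $K_n$, then $l=ip$ and the component is $g_n^{-i}(D_0)$.

Call a component $W$ of $f^{-l}(D_0)$, $l\ge1$, a *copy of order $l$* if none of $W,f(W),\dots,f^{l-1}(W)$ meets $K_n$. Then $f^l:W\to D_0$ is conformal, and we denote its inverse by $\phi_W$. The sets $f^j(W)$, $j<l$, are copies too. Copies have three further properties.

(i) *If $W\ne W'$ are copies of orders $l\le l'$, then $W'$ misses $\phi_W(K_n)$.* Indeed, if $l=l'$ the copies are disjoint. If $l<l'$, then $f^l(W')$ misses $K_n$.

(ii) *If a copy $W$ meets $g_n^{-1}(D_0)$, then $f^p(W)$ is a copy.* Indeed, order $l<p$ is excluded by (2.2), and $l=p$ would give $W=g_n^{-1}(D_0)$.

(iii) *If a copy $W$ meets $D_0$, then every component of $f^{-p}(W)$ is a copy.* Otherwise $W=f^j(g_n^{-i}(D_0))$ with $i\ge1$ and $1\le j\le p$. For $j=p$ this set contains $K_n$, and for $j<p$ it misses $D_0$.

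**Lemma 3.1.** *There are integers $m\ge2$ and $M>m+1$, independent of $n$, and a real simply connected domain $V$ with $D_M\subset V\subset D_{m+1}$, such that:*

*(a) $U:=g_n^{-1}(V)\subset V$;*

*(b) for every copy $W$, the set $\phi_W(D_m)$ lies in $U$, in $A:=V\setminus U$, or in $\mathbb C\setminus V$.*

*Proof.* Put $d_W=\operatorname{diam}\phi_W(D_1)$. By the Koebe theorem there is $C_0$ such that $\phi_W$ is $C_0d_W$-Lipschitz on $D_1$, and
$$\operatorname{dist}\big(\phi_W(D_1),\partial W\big)\ge d_W/C_0,\qquad \operatorname{dist}\big(\phi_W(D_2),\partial\phi_W(D_1)\big)\ge d_W/C_0 .$$
By (2.3), choose $m\ge 2$ so that $\partial D_m$ lies within $\eta$ of $K_n$, where $C_0^3\eta<1$. Call the sets $B_W=\phi_W(D_m)$ *blocks*.

We claim that *a connected union of finitely many blocks lies in $\phi_W(D_1)$, where $W$ has least order among the copies involved.* We use induction on the number of blocks.

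The blocks other than $B_W$ form connected unions $Y$. Each $Y$ meets $B_W$ and, by induction, lies in some $\phi_{W'}(D_1)$, where $W'\neq W$ has order at least that of $W$. If $Y\not\subset B_W$, then $Y$ meets $\phi_W(\partial D_m)$. So it comes within $C_0\eta d_W$ of $\phi_W(K_n)$, a set which $W'$ misses by (i). Hence
$$\operatorname{diam}Y\le d_{W'}\le C_0^2\eta\, d_W<d_W/C_0 ,$$
and $Y\subset\phi_W(D_1)$. The claim follows.

Next choose $M>m+1$ so that $\partial D_M$ lies within $\eta'$ of $K_n$, where $C_0\eta'<\operatorname{dist}(D_{m+2},\partial D_{m+1})$. Copies miss $K_n$. So, by the claim, a connected finite union of blocks that meets $\partial D_M$ has diameter at most $C_0\eta'$.

Take the union of $D_M$ with all blocks, and let $V^0$ be its component containing $D_M$. We have just shown that $V^0\subset D_{m+1}$. Let $V$ be $V^0$ with its holes filled in. It is real, simply connected and contained in $D_{m+1}$. No block meets $\partial V\subset\partial V^0$, so each block lies in $V$ or misses $V$.

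The set $g_n^{-1}(V^0)$ is connected, because $v_n\in V^0$. By (iii) it is the union of $g_n^{-1}(D_M)\subset D_M$ and some blocks. So it lies in $V^0$, and filling in the holes gives (a).

Finally, suppose a block $B$ meets $U$. By (ii), $f^p(B)$ is a block. It meets $V$, so it lies in $V$. Since $U$ is a component of $f^{-p}(V)$, we get $B\subset U$. This proves (b). ∎

Since $g_n\to g$, for each fixed $k$ and large $n$ we have
$$K\subset g_n^{-k}(V)\subset D_k.\tag{3.1}$$

Let $T$ be the first return map of $f$ to $V$.

**Lemma 3.2.** *On $U$ we have $T=g_n$. The rest of the domain of $T$ is a disjoint union of sets $\phi_i(V)$, on which $T=\phi_i^{-1}$. Here each $\phi_i$ is some $\phi_W$, and $\phi_i(D_m)\subset A$.*

*Proof.* The first assertion follows from (2.2). Let $z\in A$ return for the first time at moment $l$, and let $W\ni z$ be the component of $f^{-l}(D_0)$.

If $f^j(W)$ met $K_n$ for some $j<l$, it would equal $g_n^{-i}(D_0)$ with $i\ge1$. Then $f^j(z)\in g_n^{-i}(V)\subset U$, which is false. So $W$ is a copy.

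By Lemma 3.1(b), the block $B_W$ lies in $A$, and the blocks $f^j(B_W)$, $0<j<l$, miss $V$. Thus every point of $\phi_W(V)$ has first return time $l$. ∎

### 3.2. Contraction of quadratic differentials

We regard $q\in L^1(V)$ as the differential $q(z)\,dz^2$, and write $\|q\|=\|q\|_V$. The push-forward by $T$ splits as $T_*=G+S$, where
$$Gq(g_n(z))=\frac{q(z)+q(-z)}{g_n'(z)^2}\quad(z\in U),\qquad Sq=\sum_i(q\circ\phi_i)\,(\phi_i')^2 .$$
Then $\|Gq\|\le\|q\|_U$ and $\|Sq\|\le\|q\|_A$.

For $\mu\in L^\infty(V)$, let $T^*\mu$ be its pull-back as a Beltrami coefficient, extended by zero where $T$ is undefined. Then $\int (T_*q)\,\mu=\int q\,T^*\mu$.

The mass cancelled by the central fold is
$$\Delta(q):=\|q\|_U-\|Gq\|=\tfrac12\int_U\big(|q(z)|+|q(-z)|-|q(z)+q(-z)|\big).\tag{3.2}$$
The mass that eventually leaves $U$ is measured by the seminorm
$$[q]:=\sum_{j\ge0}\|G^jq\|_A=\|q\|_A+[Gq].$$
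Iterating the identity $\|q\|=\|q\|_A+\Delta(q)+\|Gq\|$ gives
$$[q]+\sum_{j\ge0}\Delta(G^jq)\le\|q\|.\tag{3.3}$$

Call $q\in L^1(V)$ *admissible* if it is holomorphic off a finite subset of $K_n$. The operator $G$ preserves this class.

**Lemma 3.3.** *If $q$ is admissible, the series $Sq$ converges on $D_{m+1}$ to a holomorphic function, and $|Sq|\le C\|q\|_A$ there.*

*Proof.* Let $d(x)=\operatorname{dist}(x,\partial A)$. Fix $z\in D_{m+1}$, and put $x_i=\phi_i(z)$ and $d_i=d(x_i)$. Since $\phi_i(D_m)\subset A$, the Koebe theorem gives
$$|\phi_i'(z)|^2\le C\operatorname{area}\phi_i(D_M),\qquad \operatorname{diam}\phi_i(D_{m+1})\le Cd_i .$$
Estimating $|q(x_i)|$ by its mean over $\mathbb D(x_i,d_i/2)$, we obtain
$$\sum_i|q(x_i)|\,|\phi_i'(z)|^2\le C\int_A|q(x)|\sum_{i:\ |x-x_i|<d_i/2}\frac{\operatorname{area}\phi_i(D_M)}{d_i^2}.$$
In the inner sum $d_i$ is comparable to $d(x)$, and the sets $\phi_i(D_M)$ are disjoint subsets of $\mathbb D(x,Cd(x))$. So that sum is bounded. ∎

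**Proposition 3.4 (Uniform contraction).** *There is $\delta>0$ such that $[Sq]\le(1-\delta)\|q\|_A$ for every admissible $q$.*

*Proof.* Otherwise, along a subsequence, there are $q_n$ with $\|q_n\|_A=1$ such that $h_n=Sq_n$ satisfies $[h_n]\to1$. Since $\|h_n\|\le1$, inequality (3.3) gives $\|h_n\|\to1$ and $\Delta(G^jh_n)\to0$ for each $j$. By Lemma 3.3 we may assume that $h_n$ converges boundedly on $D_{m+1}$ to a holomorphic function $h\not\equiv0$.

Let $h^{(j)}$ be the push-forward of $h$ under $g^j:D_{M+j}\to D_M$. It is meromorphic, and $G^jh_n\to h^{(j)}$ off a finite subset of $D_M$. Since $U\supset D_{M+2}$, Fatou's lemma shows that the integrand in (3.2) vanishes on $D_{M+2}$ for $h^{(j)}$.

Unless $h^{(j)}\equiv0$, the meromorphic function $h^{(j)}(-z)/h^{(j)}(z)$ is therefore a nonnegative constant, whose square is $1$. So every $h^{(j)}$ is even, and
$$(h^{(j+1)}\circ g)\,(g')^2=2h^{(j)} .$$

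If $h^{(j)}$ is holomorphic, the only possible pole of $h^{(j+1)}$ is $v$. But $h^{(j+1)}$ is even and $v\ne0$, so it has no pole. By induction all the $h^{(j)}$ are holomorphic.

Hence $2^jh=(h^{(j)}\circ g^j)\,((g^j)')^2$ vanishes at every critical point of $g^j$. Since $0$ is not periodic, these points form an infinite subset of $K$ as $j$ varies. So $h\equiv0$, a contradiction. ∎

Let $Q$ be the Banach space of integrable holomorphic functions on $V$. Let $Q_1$ be the space in which a simple pole at $v_n$ is also allowed. Then $T_*$ maps $Q$ to $Q_1$ with norm at most one.

**Corollary 3.5.** *For $q\in Q$ we have $\|q\|\le C\|q-T_*q\|$. The range of $\mathrm{id}-T_*:Q\to Q_1$ is closed and has codimension one.*

*Proof.* Write $q=Gq+Sq+r$. By Proposition 3.4,
$$\|q\|_A+[Gq]=[q]\le[Gq]+(1-\delta)\|q\|_A+\|r\|.$$
So $\|q\|_A\le\|r\|/\delta$, and therefore $\|q-Gq\|\le C\|r\|$. Taking $k=M+1$ and using (3.1), we get
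$$\|q\|\le\|G^kq\|+kC\|r\|\le\|q\|_{D_{M+1}}+kC\|r\|.$$
Thus $\|q\|_{V\setminus D_{M+1}}\le kC\|r\|$. By the maximum principle, $\|q\|_{D_{M+1}}\le C\|q\|_{D_M\setminus D_{M+1}}$. This proves the estimate.

Each operator $\mathrm{id}-\lambda T_*$, $0\le\lambda\le1$, is now bounded below. So they are semi-Fredholm and all have the same index. For $\lambda=0$ the range is $Q$, which has codimension one. ∎

### 3.3. The family

By Corollary 3.5 and the Hahn–Banach theorem there is $u\in L^\infty(V)$ with $\|u\|_\infty=1$ such that
$$\int(q-T_*q)\,u=0\quad(q\in Q),\qquad \sup_{q\in Q_1,\ \|q\|\le1}\Big|\int qu\Big|=1.\tag{3.4}$$
The annihilator of the range is a line invariant under conjugation, so we can take $u$ real.

Let $\mathcal B$ be the Bers map of $V$ (see §5.1), and put
$$\Phi(\mu)=\mathcal B(\mu)-\mathcal B(T^*\mu).$$
This is a bounded holomorphic map from the unit ball of $L^\infty(V)$ to $Q^*$. Its derivative at $0$ sends $\mu$ to the functional $q\mapsto\int(q-T_*q)\mu$. This derivative kills $u$. By Corollary 3.5 and Hahn–Banach, every $\ell\in Q^*$ has a preimage of norm at most $C\|\ell\|$.

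Lemma 5.1 therefore gives $\epsilon>0$, independent of $n$, and a holomorphic curve
$$\mu_t=tu+O(t^2),\qquad \|\mu_t\|_\infty\le2|t|,\qquad \mathcal B(\mu_t)=\mathcal B(T^*\mu_t),\qquad |t|<\epsilon,$$
which is real for real $t$.

Extend $\mu_t$ to the plane by pulling it back under the first landing map to $V$, and by zero at points that never land. Call the result $\hat\mu_t$. Then $f^*\hat\mu_t$ equals $\hat\mu_t$ off $V$, and equals $T^*\mu_t$ on $V$.

Let $\tilde H_t$ be the qc homeomorphism of $\mathbb C$ with Beltrami coefficient $f^*\hat\mu_t$ that fixes $0$ and a chosen real point outside $D_0$. By (T2) of §5.1, there is a qc homeomorphism $H_t$ with Beltrami coefficient $\hat\mu_t$ such that
$$H_t=\tilde H_t\quad\text{off }V .$$
Both maps depend holomorphically on $t$ [A] and are real for real $t$. Both are $\mathrm{id}+O(t)$ on bounded sets, uniformly in $n$.

The map $F_t=H_t\circ f\circ\tilde H_t^{-1}$ is a polynomial $a(t)z^2+b(t)$. It is linearly conjugate to $P_{c_n(t)}$, where $c_n(t)=a(t)b(t)$. The function $c_n$ is holomorphic and real, and $c_n(0)=c$. By (2.2),
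$$F_t^j\circ\tilde H_t=H_t\circ f^j\quad\text{on }g_n^{-1}(D_0),\qquad 1\le j\le p.\tag{3.5}$$

Put $g_{n,t}=F_t^p$. After decreasing $\epsilon$, formula (3.5) shows that these maps are uniformly bounded on $D_2$. Passing to a subsequence, we get
$$g_{n,t}(z)\to g_t(z)\quad\text{locally uniformly on }\mathbb D_\epsilon\times D_2,\qquad g_0=g .$$
The maps $g_t$ are even, real for real $t$, and quadratic-like near $K$ for small $t$.

### 3.4. Transversality

Let $\dot g_n,\dot g,\alpha_n,\tilde\alpha_n$ be the derivatives at $t=0$ of $g_{n,t},g_t,H_t,\tilde H_t$ respectively. On $V$ we have $\bar\partial\alpha_n=u$ and $\bar\partial\tilde\alpha_n=T^*u$. The difference $\zeta_n=\tilde\alpha_n-\alpha_n$ vanishes off $V$. Differentiating (3.5) gives
$$\dot g_n=\alpha_n\circ g_n-g_n'\tilde\alpha_n.\tag{3.6}$$
The functions $\alpha_n,\tilde\alpha_n$ are normalized and have $\bar\partial$-derivatives bounded by $1$. So we may assume that they converge uniformly on $D_0$.

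**Proposition 3.6.** *The function $\dot g$ is not horizontal.*

*Proof.* Suppose that (2.1) holds on $D_s$, where $s>M$.

*Step 1: a solution off the Julia set.* On $\mathbb C\setminus K_n$ define
$$\gamma_n=\alpha_n+\sum_{j\ge0}\frac{\zeta_n\circ g_n^j}{(g_n^j)'} ,$$
where the $j$-th term is taken to be zero off $g_n^{-j}(V)$. The sum is locally finite, and $\gamma_n=\alpha_n$ off $V$.

By (3.6), $\dot g_n=\gamma_n\circ g_n-g_n'\gamma_n$ on $g_n^{-1}(D_0)\setminus K_n$. Since $T^*u=g_n^*u$ on $U$, the sum for $\bar\partial\gamma_n$ telescopes, and
$$\bar\partial\gamma_n=(g_n^j)^*(T^*u)\quad\text{on }g_n^{-j}(A).\tag{3.7}$$
In particular $|\bar\partial\gamma_n|\le1$ on $V\setminus K_n$.

The $\gamma_n$ converge locally uniformly on $D_2\setminus K$ to a function $\gamma$. The difference $\xi=w-\gamma$ satisfies $\xi\circ g=g'\xi$ on $D_s\setminus K$.

*Step 2: gluing.* Fix a smooth function $\kappa$, with $0\le\kappa\le1$, that has compact support in $D_s$ and equals $1$ on $D_{s+1}$. For $N>s$, put $\kappa_N=\kappa\circ g^{N-s}$ on $D_N$ and $\kappa_N=0$ elsewhere. Invariance of $\xi$ gives
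$$|\xi\,\bar\partial\kappa_N|=|\xi\,\bar\partial\kappa|\circ g^{N-s}\le C ,$$
with $C$ independent of $N$.

For fixed $N$ and large $n$, let
$$\theta_n=(1-\kappa_N)\gamma_n+\kappa_Nw-\alpha_n .$$
This function is continuous and vanishes off $V$. By (3.6) and (2.1), $\alpha_n(v_n)=\dot g_n(0)\to\dot g(0)=w(v)$. Hence $\theta_n(v_n)\to0$.

On $V$ we have
$$u+\bar\partial\theta_n=(1-\kappa_N)\,\bar\partial\gamma_n+\kappa_N\,\bar\partial w+(w-\gamma_n)\,\bar\partial\kappa_N .$$
For $n$ large in terms of $N$, this function is bounded by a constant independent of $N$. It vanishes a.e. on $K$ and equals $\bar\partial\gamma_n$ off $D_N$. By (3.1), it differs from $\bar\partial\gamma_n\cdot\mathbf 1_{V\setminus g_n^{-N}(V)}$ only on $D_N\setminus K$.

*Step 3: integration.* Let $q\in Q_1$ with $\|q\|\le1$. Since $(z-v_n)q$ is holomorphic on $D_M$, we have $|q(z)|\le C/|z-v_n|$ on $D_{M+1}$. Therefore
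$$\|q\|_{D_N\setminus K}\le C\operatorname{area}(D_N\setminus K)^{1/2},$$
which tends to $0$ as $N\to\infty$. By (T3) of §5.1,
$$\Big|\int q\,\bar\partial\theta_n\Big|\le C|\theta_n(v_n)|,$$
which tends to $0$ as $n\to\infty$. Finally, by (3.7),
$$\int_{V\setminus g_n^{-N}(V)}q\,\bar\partial\gamma_n=\sum_{j<N}\int_A(G^jq)\,T^*u=\int(\Sigma q)\,u,\qquad\text{where }\Sigma=\sum_{j<N}SG^j .$$
Choosing first $N$ and then $n$ large, we conclude that
$$\Big|\int qu-\int(\Sigma q)\,u\Big|\le\frac\delta3\|q\|\qquad\text{for all }q\in Q_1.\tag{3.8}$$

The operator $\Sigma$ maps $Q_1$ into $Q$, and $\|\Sigma q\|\le[q]\le\|q\|$. Proposition 3.4 gives $[\Sigma q]\le(1-\delta)[q]$. So $\|\Sigma^2q\|\le(1-\delta)\|q\|$. Applying (3.8) to $q$ and to $\Sigma q$, we obtain
$$\Big|\int qu\Big|\le\Big(1-\frac\delta3\Big)\|q\|\qquad\text{for all }q\in Q_1.$$
This contradicts (3.4). ∎

## 4. Consequences

### 4.1. Proof of Theorem 1.4

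*Step 1: there are arbitrarily small real $t$ for which $g_t$ has an attracting cycle.* For a real even map $\tilde g$ near $g$, let $\beta(\tilde g)$ be the continuation of $\beta$, and put
$$\Lambda(\tilde g)=\tilde g(0)+\beta(\tilde g).$$
If $\Lambda(\tilde g)\ge0$, the interval $[-\beta(\tilde g),\beta(\tilde g)]$ is invariant, so $K(\tilde g)$ is connected. If $\Lambda(\tilde g)=0$, then $\chi(\tilde g)=-2$. The function $t\mapsto\Lambda(g_t)$ is analytic, and $\Lambda(g)\ge0$.

Suppose $\Lambda(g_t)<0$ for all small real $t\ne0$. Then $\Lambda(g_t)=O(t^2)$. The derivative of $\Lambda$ at $g$ in the direction $z^2$ is $\beta^2/(1-g'(\beta))\ne0$. So there are maps $\tilde g_t=g_t+\tau(t)z^2$ with $\tau(t)=O(t^2)$ and $\Lambda(\tilde g_t)=0$. They are all hybrid conjugate to $g$. By Lemma 2.1, $\dot g$ is horizontal, contrary to Proposition 3.6.

Hence, after replacing $t$ by $-t$ if necessary, $K(g_t)$ is connected for all small $t\ge0$. By Lemma 2.1 and Proposition 3.6, the continuous real function $\chi(g_t)$ is not constant on any interval $[0,t_0]$. By Theorem 2.3 it takes a value in $\mathcal R$ on each such interval. This completes Step 1.

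*Step 2: the functions $c_n$ are univalent on a fixed disk $\mathbb D_\rho$.* Conjugate $g_{n,t}$ and $g_t$ linearly so that the coefficient of $z^2$ becomes $1$. The normalized germ of $g_{n,t}=F_t^p$ at $0$ depends on $t$ only through $c_n(t)$.

Some Taylor coefficient $\sigma(t)$ of the normalized $g_t$ has $\sigma'(0)\ne0$. Otherwise $\dot g$ would be the derivative of a family of linear conjugates of $g$, and (2.1) would hold with $w$ linear.

The corresponding coefficients $\sigma_n(t)$ converge to $\sigma(t)$ uniformly near $0$, so they are univalent on a fixed disk $\mathbb D_\rho$. Since $\sigma_n$ factors through $c_n$, the function $c_n$ is univalent there too.

*Step 3: the gaps.* Attracting cycles persist under perturbation. So, by Step 1, there is a nondegenerate interval $L\subset(-\rho/2,\rho/2)$ such that $g_{n,t}$ has an attracting cycle in $D_2$ for all $t\in L$ and all large $n$. Then $L_n=c_n(L)$ is an interval in $\mathcal R$. By Step 2 and the Koebe theorem,
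$$\operatorname{dist}(c,L_n)\le C|c_n'(0)|\le C'|L_n| .$$

By (3.5) and (2.2), the sets $F_t^j(D_2)$, $0<j<p_n$, miss $D_2$. So the attracting cycles for parameters in $L_n$ have period at least $p_n$. A quadratic polynomial has at most one attracting cycle. Hence the measure of the set of parameters with attracting period at least $p_n$ tends to zero, and so $|L_n|\to0$. ∎

### 4.2. Proof of Theorems 1.3 and 1.1

By Theorem 1.4, a parameter with infinitely many primitive levels is not a density point of $\mathcal I$. By the Lebesgue density theorem, these parameters form a null set.

For any other $c\in\mathcal I$, all but finitely many renormalizations are doublings. There are countably many such combinatorial types. By Theorem 2.3, each is realized by at most one parameter.

Hence $\mathcal I$ has measure zero. Together with Theorem 1.2, this proves Theorem 1.1. ∎

## 5. Appendix: Analytic tools

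### 5.1. Teichmüller theory of a disk

Let $V$ be a bounded simply connected domain, with no assumption on its boundary. Let $Q$ be the space of integrable holomorphic functions on $V$. The following facts are classical.

**(T1) The Bers embedding** [GL]. There is a holomorphic map $\mathcal B$ from the open unit ball of $L^\infty(V)$ to $Q^*$, bounded by an absolute constant, whose fibers are the Teichmüller equivalence classes. It satisfies $\mathcal B(0)=0$, and $D\mathcal B(0)\mu$ is the functional $q\mapsto\int q\mu$. If $V$ is real, $\mathcal B$ commutes with conjugation. Here the Bers space of Schwarzian derivatives is identified with $Q^*$ through $D\mathcal B(0)$.

**(T2) Gluing** [EM], [DH1, Lemma 2]. If $\mathcal B(\mu)=\mathcal B(\mu')$, there is a qc homeomorphism $\psi$ of $\mathbb C$ that is the identity off $V$ and satisfies $\psi^*\mu=\mu'$ on $V$. Consequently, suppose $\mu$ and $\mu'$ are extended by one and the same coefficient off $V$. Then the two Beltrami equations have solutions that agree off $V$.

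**(T3) Integration by parts.** Let $\theta$ be continuous on $\mathbb C$ and zero off $V$, with $\bar\partial\theta$ bounded. If $q$ is integrable on $V$ and holomorphic except for at most a simple pole at $x$, then
$$\int_V q\,\bar\partial\theta=-\pi\,\theta(x)\operatorname{Res}_xq .$$
This follows from the Cauchy–Pompeiu formula and Bers' theorem [B] that rational functions with simple poles off $V$ are dense in $Q$.

### 5.2. A uniform implicit function lemma

Let $X,Y$ be complex Banach spaces with isometric conjugations. A vector is *real* if conjugation fixes it.

**Lemma 5.1.** *Let $\Phi$ be a holomorphic map from the unit ball of $X$ to $Y$ that commutes with conjugation, with $\Phi(0)=0$ and $\|\Phi\|\le C$. Suppose that every $y\in Y$ has a $D\Phi(0)$-preimage of norm at most $C\|y\|$. Let $u\in\ker D\Phi(0)$ be real with $\|u\|\le1$.*

*Then there are $\epsilon=\epsilon(C)>0$ and a holomorphic curve $\mu_t=tu+O(t^2)$, $|t|<\epsilon$, such that $\Phi(\mu_t)=0$, $\|\mu_t\|\le2|t|$, and $\mu_t$ is real for real $t$.*

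*Proof.* We use Cauchy's method of majorants. Write $\Phi(\mu)=\sum_{k\ge1}\Phi_k(\mu,\dots,\mu)$, with $\Phi_k$ symmetric and $k$-linear. The Cauchy estimates and polarization give $\|\Phi_k\|\le Ce^k$.

We look for $\mu_t=\sum_{j\ge1} u_jt^j$ with $u_1=u$. For $j\ge2$ we must solve
$$\Phi_1u_j=-\sum_{k\ge2}\ \sum_{j_1+\dots+j_k=j}\Phi_k(u_{j_1},\dots,u_{j_k}).$$
The right side is real and involves only earlier coefficients. Choose a solution of norm at most $C$ times the norm of the right side, and average it with its conjugate.

By induction, $\|u_j\|$ is at most the $j$-th Taylor coefficient of the solution $y(t)=t+O(t^2)$ of the scalar equation
$$y=t+C^2\sum_{k\ge2}(ey)^k .$$
This solution is analytic on a disk that depends only on $C$, and the lemma follows. ∎
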